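\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\eps}{\epsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Logarithmic sparsity of integral points]{Logarithmic sparsity of integral points, with an exponent depending only on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
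Consider an $n$-dimensional quasi-projective variety over a number field that carries a geometric variation of Hodge structure whose period map has zero-dimensional fibers. Ellenberg, Lawrence and Venkatesh showed that it has $O_\eps(B^\eps)$ $S$-integral points of height at most $B$. We prove the bound $O((\log B)^{2n^2})$.

The exponent is the same for every number field, every $S$ and every variation of Hodge structure. No such uniformity holds for tori or abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K\subset\C$, a finite set $S$ of its primes, and a quasi-projective $K$-variety $X^\circ\subset\P^N$ of dimension $n$. We count the $S$-integral points of $X^\circ$ (see \S\ref{notation}) whose multiplicative height is at most $B$, where $B\ge 3$.

\begin{thm}\label{thm1}
Suppose that $X^\circ_\C$ carries a geometric variation of Hodge structure whose period map has zero-dimensional fibers. Then
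\begin{equation}\label{main}
\#\{S\text{-integral points of $X^\circ$ of height at most } B\}=O\big((\log B)^{2n^2}\big).
\end{equation}
\end{thm}

A variation is called geometric if it is a direct summand of the cohomology of a smooth projective family over $X^\circ_\C$. The hypothesis is exactly that of Ellenberg, Lawrence and Venkatesh \cite[Theorem 1.1]{ELV}, whose bound is $O_\eps(B^\eps)$.

The implied constant in \eqref{main} may depend on everything except $B$. The main point is that the exponent depends only on $n$. It does not involve $K$, $S$, or the rank or weight of the variation.

We obtain Theorem \ref{thm1} from a statement with no hypothesis on the period map, which sharpens \cite[Theorem 1.2]{ELV} in the same way.

\begin{thm}\label{thm2}
Let $\pi:\mathfrak X\to X^\circ$ be a smooth projective morphism over $K$, and let $\Phi$ be the period map of $R^i\pi_*\Q$ for some $i\geq 0$. Then the $S$-integral points of $X^\circ$ of height at most $B$ are contained in $O((\log B)^{2n^2})$ geometrically irreducible $K$-subvarieties, each of which lies in a fiber of $\Phi$.
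\end{thm}

Here a subvariety \emph{lies in a fiber} if it meets $X^\circ$ and $\Phi$ is locally constant along it. The universal hypersurface gives the following.

\begin{cor}\label{cor}
Fix $k\ge2$, $d\ge3$ and a finite set $S$ of rational primes, and put $n=\binom{k+d-1}{d}-1$. Consider forms of degree $d$ in $k$ variables whose coefficient vector has height at most $B$. Those with coefficients in $\Z[1/S]$ and discriminant in $\Z[1/S]^\times$ fall into $O((\log B)^{2n^2})$ orbits of $\GL_k(\Z[1/S])$. Those with coefficients in $\Z$ and a prescribed nonzero discriminant fall into $O((\log B)^{2n^2})$ orbits of $\SL_k(\Z)$.
\end{cor}

The bound $O_\eps(B^\eps)$ was extended to varieties with large fundamental group by Brunebarbe and Maculan \cite{BM}, and to variations of mixed Hodge structure by Chiu \cite{Chiu1}. The problem of making it more precise is raised in \cite[\S1.1]{ELV}. Chiu \cite{Chiu2} has recently covered the rational points of bounded height on a smooth proper variety by polylogarithmically many proper subvarieties. He assumes a tower of \'etale covers with a height comparison and a bound on the number of twists, and he verifies these assumptions for abelian varieties.

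A bound like \eqref{main} is false for general varieties with large fundamental group, and also for mixed variations. Indeed $\mathbb G_m(\Z[1/S])$ has $\asymp(\log B)^{\#S}$ points of height at most $B$. An elliptic curve of rank $\rho$ has $\asymp(\log B)^{\rho/2}$, and $\rho$ is unbounded as $K$ grows.

The Lang--Vojta conjecture predicts that the set in Theorem \ref{thm1} is finite; see \cite{JL}. We do not prove this. For hypersurfaces of large dimension and degree, Lawrence and Venkatesh \cite{LV} proved that the integral points are not Zariski dense. That result and ours are independent of each other.

\subsection{Discussion of the proof}

We keep the basic idea of \cite{ELV}: lift the points to \'etale covers, and apply there the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. Put $T=\log B$. The covers will have degree about $M=T^n$. The usual way to lift all the points is to use every twist of a cover that is unramified outside $S$. The available bound for the number of twists is a power of $M$ that depends on $K$ and $S$, and this is what we must avoid.

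By a lemma of Faltings, which is also the starting point of \cite{LV}, we may assume that the $\ell$-adic Galois representations at all our points have the same trace. Fix one of them, and add it to the local system as a constant summand. The Galois image at each of our points is then small in a semisimple quotient of the enlarged monodromy group. The maximal subalgebras of codimension $e$ in a semisimple Lie algebra move in families of dimension at most $e$. It follows that $O(M)$ covers of degree about $M$ suffice to lift all the points (Lemma \ref{groups}). This step is close in spirit to the approximation principle of Finis and Lapid \cite{FL}, and it is the step that fails for $\mathbb G_m$.

We apply this to the monodromy of an arbitrary curve $C\subset X^\circ$. A volume estimate (Lemma \ref{loops}), in the tradition of Hwang--To \cite{HT} and Brunebarbe \cite{Br}, shows that the resulting covers of $C$ sit inside congruence covers of $X^\circ$ of level $\ell^{O(T)}$. On those we use an interpolation determinant with multiplicities, as in transcendence theory \cite{La}. We let the multiplicity tend to infinity with the cover fixed, so we never need equations or height comparisons for the cover. The outcome is that a curve of degree $D$ contains $O(DT^{2n})$ of our points, apart from very singular ones (Lemma \ref{curves}).

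Finally, if the points on some subvariety lay on no hypersurface section of degree $O(T^{2n})$, we could pass a curve through too many of them. After $n$ such sections, B\'ezout's theorem gives the exponent $2n^2$.

We add two comments on possible refinements.
\begin{itemize}
\item The family $\pi$ serves only to provide a polarizable integral variation whose $\ell$-adic completion, for one large $\ell$, extends to a lisse sheaf on an integral model. The proof of Theorem \ref{thm2} applies to any such variation.
\item By considering powers of $X^\circ$ one sees that an exponent $o(n)$ in Theorem \ref{thm1} would imply the bound $O_\eps((\log B)^\eps)$. We do not know how to obtain even an exponent $O(n)$.
\end{itemize}

\subsection{Notation and integral models}\label{notation}

Varieties are reduced and irreducible, but need not be geometrically irreducible. We write $\Kb\subset\C$ for the algebraic closure of $K$, and $\oo$, $\oo_S$ for the rings of integers and $S$-integers. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $\C_v$ is the completed algebraic closure of $K_v$. We put $n_v=[K_v:\Q_v]$ and $\|a\|_v=\max(1,|a_1|_v,\dots,|a_n|_v)$.

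Let $X$ be the closure of $X^\circ$ in $\P^N$, and let $\mathcal X$ be its closure in $\P^N_{\oo_S}$. Let $\mathcal X^\circ\subset \mathcal X$ be the complement of the closure of $X\setminus X^\circ$. An $S$-integral point is an element of $\mathcal X^\circ(\oo_S)$. A change of model is absorbed by enlarging $S$.

\section{Some results used in the proof}

We begin with standard facts from Hodge theory. For (a) see \cite[\S7]{Sch}, and for (b) see \cite{KO}. The last assertion of (c) follows from \cite[Theorem 9.1]{GS} and the Ahlfors--Schwarz lemma.

\begin{lem}\label{hodge}
Let $W$ be a smooth connected complex variety with a polarized integral variation of Hodge structure.
\begin{itemize}
\item[(a)] The period map is constant if and only if the monodromy is finite.
\item[(b)] For a variation $R^i\pi_*\Z$, the tangent vectors killed by the derivative of the period map form a Zariski-closed set.
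\item[(c)] Let $W$ be a curve. With respect to the Hodge metric, the flat connection is $\mathsf D+\theta+\theta^*$. Here $\mathsf D$ is unitary, and the derivative $\theta$ of the period map is a $\mathsf D$-holomorphic one-form with values in nilpotent endomorphisms. If $\theta\neq0$, then $W$ is hyperbolic, and the norm of $\theta$ in the hyperbolic metric is bounded in terms of the Hodge numbers.
\end{itemize}
\end{lem}

\begin{lem}[Faltings; see {\cite[Th\'eor\`eme 3.1]{De}}]\label{faltings}
Given $K,S,\ell,r$, there is a finite set of primes outside $S$ with the following property. The trace of a continuous representation $\Gal(\Kb/K)\to\GL_r(\Q_\ell)$ unramified outside $S$ is determined by the traces of Frobenius at these primes.
\end{lem}

Put $G=\GL_r(\Z_\ell)\times\GL_r(\Z_\ell)$, and let $G_j$ be the kernel of reduction modulo $\ell^j$.

\begin{lem}\label{lie}
If $\ell>2r^2$, then the logarithm gives a bijection between closed subgroups of $G_1$ and $\Z_\ell$-Lie subalgebras of $\ell M_r(\Z_\ell)^2$. It preserves the index of one subgroup in another.
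\end{lem}

\begin{proof}
The bijection is due to Ilani; see \cite[Theorem E]{GK}. It takes $G_j$ to $\ell^jM_r(\Z_\ell)^2$, so it preserves finiteness of the index. Modulo $\ell^j$ the groups and the Lie rings are finite and nilpotent. So on either side an inclusion has index $\ell^s$ exactly when a maximal chain between its two terms has length $s$.
\end{proof}

The next estimate is due to Oesterl\'e \cite{Oe}. We recall the argument because we need its uniformity.

\begin{lem}\label{oesterle}
Let $Z\subset\A^a_{\Q_\ell}$ be a closed set of dimension at most $e$, whose components have total degree $\delta$. The points of $Z$ with coordinates in $\Z_\ell$ occupy at most $\delta\ell^{et}$ classes modulo $\ell^t$.
\end{lem}

\begin{proof}
We may take $Z$ irreducible of dimension $e$. Let $\mathcal Z\subset\A^a_{\Z_\ell}$ be its closure and $\overline Z$ the special fiber, so that $\deg\overline Z\le\delta$. Intersecting with $e$ general combinations of the $x_i^\ell-x_i$ gives
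\[\sum_{P\in\F_\ell^a}\operatorname{mult}_P\overline Z\le\ell^e\deg\overline Z.\]
Rescale the residue disc of $P$ to the unit disc. The new special fiber is an affine part of the projectivized tangent cone of $\mathcal Z$ at $P$, so its degree is at most $\operatorname{mult}_P\mathcal Z\le\operatorname{mult}_P\overline Z$. After $t$ such steps, the special fibers attached to the classes modulo $\ell^t$ have total degree at most $\delta\ell^{et}$. Each occupied class contributes at least $1$.
\end{proof}

\begin{lem}\label{maximal}
Let $\mathfrak s$ be a semisimple Lie algebra over a field $F$ of characteristic zero. The Zariski closure, in the Grassmannian, of the set of maximal proper subalgebras of codimension $e$ has dimension at most $e$.
\end{lem}

\begin{proof}
A maximal subalgebra $\mathfrak m$ is parabolic or reductive in $\mathfrak s$ \cite[Ch.\ VIII, \S10]{Bou}. In the second case it is either semisimple or, by maximality, the centralizer of a semisimple element. Over $\overline F$, subalgebras of these three kinds fall into finitely many conjugacy classes; for the semisimple ones see \cite{Ri}. The class of $\mathfrak m$ has dimension at most $e$, because $\mathfrak m$ normalizes itself.
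\end{proof}

Finally, we need bounds for the Hilbert function $H_V$ of a projective algebraic set. The upper bound is the main theorem of \cite{Ch}, and the lower bound follows from \cite[Corollaire 3]{CP}. See also \cite{AV} and \cite[\S2.1]{BS}.

\begin{thm}[Chardin; Chardin--Philippon]\label{hilbert}
Let $V\subset\P^N_{\Kb}$ be reduced, of pure dimension $k$ and degree $D$. Then $H_V(\nu)\le D\binom{\nu+k}{k}$. If $V$ is a union of irreducible components of the zero set of a family of forms of degree at most $\delta$, then
\[H_V(\nu)\ge D\binom{\nu-N\delta+k}{k}\qquad(\nu>N\delta).\]
\end{thm}

\section{Reduction to Theorem \ref{thm2}}

\subsection*{Deduction of Corollary \ref{cor}}
We use three facts from \cite[\S3]{ELV}. For binary forms and cubic surfaces the number of orbits is known to be finite. In the other cases, an irreducible variety of smooth hypersurfaces lying in a fiber of the period map is contained in one $\GL_k(\C)$-orbit. And each such orbit contains a bounded number of the integral orbits counted in the Corollary. It therefore suffices to apply Theorem \ref{thm2} to the universal smooth hypersurface, whose base is open in $\P^n$.

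\subsection*{Deduction of Theorem \ref{thm1}}
The given variation is a summand of the degree $i$ cohomology of a family over $X^\circ_\C$. As in \cite[\S3]{ELV}, spread this out to a smooth projective family over $X^\circ_{\Kb}\times W$, where $W$ is a $\Kb$-variety. Since $W(\C)$ is connected, the cohomology local systems on the slices $X^\circ_\C\times\{w\}$ are all isomorphic.

Choose $w\in W(\Kb)$, enlarge $K$ so that the family on this slice is defined over $K$, and apply Theorem \ref{thm2} to it on each component of $X^\circ$. By Lemma \ref{hodge}(a), the local system has finite monodromy on the smooth locus of each subvariety obtained. By the same lemma the original period map is constant there. So each of these subvarieties is a point.

\section{Proof of Theorem \ref{thm2}}

The first two lemmas do not involve integral points. For square matrices $g_1,g_2,g_3$, put
\[\beta(g_1,g_2,g_3)=\tr\big((g_1g_2-g_2g_1)g_3\big).\]
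Over an algebraically closed field of characteristic zero, an algebra of matrices can be made triangular if and only if $\beta$ vanishes on it. Indeed the kernel of the trace form is the radical, so both conditions say that the algebra is commutative modulo its radical.

\subsection{Large monodromy on a curve}

\begin{lem}\label{loops}
Let $C$ be a smooth connected complex algebraic curve, carrying a polarized integral variation of Hodge structure with nonconstant period map. Then the monodromy group contains elements $g_1,g_2,g_3$ with
\[0<|\beta(g_1,g_2,g_3)|\le(2|\chi(C)|)^{c},\]
where $c$ depends only on the Hodge numbers.
\end{lem}

\begin{proof}
All constants in this proof depend only on the Hodge numbers. Let $r$ be the rank, and write $\theta=\Theta\,d\zeta$ in a local coordinate. The length element $ds=|\Theta|\,|d\zeta|$ has isolated zeros, so it defines a distance on $C$. Lengths, balls and Lipschitz constants will refer to this distance. Let $\omega$ be its area form. By Lemma \ref{hodge}(c), $C$ is hyperbolic and $0<\omega(C)<\infty$. Call a connected open set \emph{triangular} if its monodromy preserves a complete flag over $\C$.

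\begin{quote}
\emph{Claim.} Let $\varphi:C\to[0,1]$ be $1$-Lipschitz, with support in an open set whose components are triangular. Then $\omega(\{\varphi=1\})\ll\omega(\{0<\varphi<1\})$.
\end{quote}

On a triangular component, let $v_k$ be a local flat generator of the determinant of the $k$th step of the flag. The function $u=\sum_k\log|v_k|^2$ is defined up to additive constants. For a flat section $v$ of an exterior power, Lemma \ref{hodge}(c) gives
\[\partial_\zeta|v|^2=-2\langle\Theta v,v\rangle,\qquad \partial_{\bar\zeta}\partial_\zeta|v|^2=2|\Theta v|^2+2|\Theta^*v|^2.\]
Hence $|du|\ll ds$. Also, in an orthonormal basis adapted to the flag,
\[\partial_{\bar\zeta}\partial_\zeta u=2\sum_{a,b}|a-b|\,|\Theta_{ab}|^2\gg|\Theta|^2.\]
The last inequality holds by compactness, since no nonzero nilpotent matrix is diagonal. Thus $dd^cu\gg\omega$.

Choose compactly supported cutoffs $\eta_\nu:C\to[0,1]$ tending to $1$, with Dirichlet integrals tending to $0$; logarithmic cutoffs at the punctures will do. Stokes' theorem gives
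\[\int\eta_\nu\varphi\,\omega\ll\Big|\int\eta_\nu\,d\varphi\wedge d^cu\Big|+\Big|\int\varphi\,d\eta_\nu\wedge d^cu\Big|.\]
The first term is $\ll\omega(\{0<\varphi<1\})$, and the second tends to $0$ by Cauchy--Schwarz. This proves the Claim.

Let $C_0$ be the set where the hyperbolic injectivity radius is at least a small absolute constant $\eps$. It is nonempty and is covered by $O(|\chi(C)|)$ hyperbolic discs of radius $1$. The components of the set where the injectivity radius is less than $2\eps$ have cyclic fundamental group, so they are triangular. Apply the Claim to $\varphi=\min(1,\operatorname{dist}(\cdot,C_0))$. It shows that the $1$-neighbourhood of $C_0$ has area $\gg\omega(C)$. By Lemma \ref{hodge}(c), this neighbourhood is covered by $O(|\chi(C)|)$ balls of some radius $R_0=O(1)$. So there is a point $x$ such that the area $a(R)$ of the open ball of radius $R$ about $x$ satisfies
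\[a(R_0)\gg\omega(C)/|\chi(C)|.\]

If the ball of radius $R+2$ is triangular, the Claim gives $a(R)\ll a(R+1)-a(R)$. So $a(R)$ grows exponentially as long as the balls are triangular. Since $a(R)\le\omega(C)$, some ball of radius $R\ll\log(2|\chi(C)|)$ is not triangular.

The fundamental group of this ball is generated by loops at $x$ of length at most $2R+1$: cut any loop into short arcs, and join their ends to $x$. The monodromy along such a loop has Hodge operator norm $e^{O(R)}$. Words of length at most $r^2$ in these matrices span the algebra that they generate. Since $\beta$ is trilinear, it is nonzero on some triple of such words, and its value there is at most $e^{O(R)}$ in absolute value.
\end{proof}

\subsection{Construction of suitable covers}

Call a closed subgroup of $G_1$ \emph{isospectral} if $\tr g=\tr g'$ for each of its elements $(g,g')$.

\begin{lem}\label{groups}
Let $\ell>2r^2$. There is an integer $c=c(r,\ell)$ with the following property. Let $m\ge1$ and $1\le M\le\ell^m$. Let $\Pi\subset G_1$ be a closed subgroup containing elements $(g_1,1),(g_2,1),(g_3,1)$ with $\beta(g_1,g_2,g_3)\notin\ell^m\Z_\ell$. Then there is a list of at most $cM$ subgroups $J$, satisfying
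\[\Pi\cap G_{cm}\subset J\subset\Pi,\qquad M\le[\Pi:J]\le cM,\]
such that every isospectral subgroup of $\Pi$ is contained in one of them.
\end{lem}

\begin{proof}
Suppose that for each integer $\nu\geq1$ there is a counterexample $(m_\nu,M_\nu,\Pi_\nu)$ with $c=\nu$. Fix a nonprincipal ultrafilter; ``almost all $\nu$'' refers to it. We pass to a limit that forgets the parts of $\Pi_\nu$ lying much deeper than $\ell^{m_\nu}$.

\emph{Step 1: the limit.} The ultrapower $\OO$ of $\Z_\ell$ is a henselian valuation ring. Put
\[\varpi=(\ell^{m_\nu})_\nu,\qquad \mathfrak q=\bigcap_{k\ge1}\varpi^k\OO,\qquad R=\OO/\mathfrak q.\]
The ideal $\mathfrak q$ is prime and does not contain $\varpi$. So $R$ is a valuation ring, and its fraction field $F$ has characteristic zero. The localization $\OO_{\mathfrak q}$ is henselian with residue field $F$, so there is a section $\iota:F\to\OO_{\mathfrak q}$. Since $\mathfrak q\OO_{\mathfrak q}=\mathfrak q$, we have $\iota(R)\subset\OO$.

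Let $\mathfrak P\subset M_r(\OO)^2$ be the ultraproduct of the Lie algebras $\log\Pi_\nu$. By elementary divisors, $\mathfrak P=\bigoplus\OO a_ie_i$ for a basis $(e_i)$ of $M_r(\OO)^2$. Its image $\overline{\mathfrak P}$ in $M_r(R)^2$ is free on the $a_ie_i$ with $a_i\notin\mathfrak q$. All these $a_i$ divide $\varpi^k$ for some integer $k$. Therefore
\begin{equation}\label{depth}
\mathfrak P\cap\varpi^{k+1}M_r(\OO)^2\ \text{ maps into }\ \varpi\overline{\mathfrak P}.
\end{equation}
Let $\mathfrak g=\overline{\mathfrak P}\otimes_RF$, and let $\mathfrak s$ be the quotient of $\mathfrak g$ by its radical.

\emph{Step 2: isospectral subgroups give proper subalgebras of $\mathfrak s$.} Let $\mathfrak k\subset\mathfrak g$ be the ideal of elements with second component zero. By Cayley--Hamilton, each $g_i$ is a polynomial of degree less than $r$ in $\ell^{-1}\log g_i$, with coefficients in $\Z_\ell$. So the limits of the $g_i$ lie in the unital associative algebra generated by $\mathfrak k$. If $\mathfrak k$ were solvable, Lie's theorem would put the limit of $\beta(g_1,g_2,g_3)$ in $\mathfrak q\subset\varpi\OO$, contrary to hypothesis. Hence $\mathfrak k$ has nonzero image $\mathfrak s_1$ in $\mathfrak s$.

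Let $H_\nu\subset\Pi_\nu$ be isospectral subgroups, and let $\mathfrak h\subset\mathfrak g$ be spanned by the image of the ultraproduct of the $\log H_\nu$. The two components of an element of $H_\nu$ have the same eigenvalues, so $\tr\xi^2=\tr\xi'^2$ for all $(\xi,\xi')\in\mathfrak h$. Suppose that $\mathfrak h$ surjects onto $\mathfrak s$. By Levi's theorem, $\mathfrak s_1$ lifts to a subalgebra of $\mathfrak h$. This lift is perfect and lies in $\mathfrak k+\operatorname{rad}\mathfrak g$, so it lies in $\mathfrak k$. It is then a nonzero semisimple subalgebra of $M_r(F)$ on which $\tr\xi^2=0$, contradicting Cartan's criterion. So the image of $\mathfrak h$ in $\mathfrak s$ is proper.

\emph{Step 3: the list.} The image of $\overline{\mathfrak P}$ in $\mathfrak s$ is a finitely generated torsion-free $R$-module. Choose a basis, identifying it with $R^a$ and $\mathfrak s$ with $F^a$. The surjection $\mathfrak P\to(R/\varpi)^a=(\OO/\varpi)^a$ is given by a matrix. It is therefore the ultraproduct of linear maps
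\[\psi_\nu:\log\Pi_\nu\longrightarrow(\Z/\ell^{m_\nu})^a.\]
For almost all $\nu$ the map $\psi_\nu$ is surjective, and by \eqref{depth} it kills $\log(\Pi_\nu\cap G_{(k+1)m_\nu})$.

For $1\le e\le a$, let $Z_e$ be the closed subset of the Grassmannian in Lemma \ref{maximal}. Apply $\iota$ to its equations. The result is the ultraproduct of closed sets $Z_{e,\nu}$ over $\Q_\ell$. For almost all $\nu$ these have dimension at most $e$ and bounded total degree.

Let $t=t_{e,\nu}$ be the least integer with $\ell^{et}\ge M_\nu$, so that $0\le t\le m_\nu$. For $W\in Z_{e,\nu}(\Q_\ell)$, let $\mathfrak j(W)$ be the preimage under $\psi_\nu$ of
\[(W\cap\Z_\ell^a)+\ell^t\Z_\ell^a.\]
It has index $\ell^{et}\in[M_\nu,\ell^aM_\nu]$ in $\log\Pi_\nu$. Lemma \ref{oesterle}, applied in the standard charts of the Grassmannian, shows that there are $O(\ell^{et})=O(M_\nu)$ distinct modules $\mathfrak j(W)$, uniformly in $\nu$. List the groups $\exp\mathfrak j(W)$, for all $e$ and all $W$ such that $\mathfrak j(W)$ is a Lie subalgebra. By Lemma \ref{lie}, for almost all $\nu$ this list meets the requirements on number, level and index with $c=\nu$.

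For almost all $\nu$ there is therefore an isospectral subgroup $H_\nu$ contained in no group on the list. By Step 2, the image in $\mathfrak s$ of the corresponding $\mathfrak h$ lies in a maximal subalgebra $\mathfrak m$, of codimension $e$ say. Applying $\iota$ to $\mathfrak m$ gives a subspace that is an ultraproduct of points $W_\nu\in Z_{e,\nu}(\Q_\ell)$. Its intersection with $\OO^a$ reduces to $\mathfrak m\cap R^a$, because $\mathfrak m\cap R^a$ is a direct summand of $R^a$. So the ultraproduct of the $\mathfrak j(W_\nu)$ is the preimage in $\mathfrak P$ of
\[(\mathfrak m\cap R^a)+(\ell^{t_{e,\nu}})_\nu R^a.\]
This preimage is a Lie subalgebra containing the ultraproduct of the $\log H_\nu$. Hence, for almost all $\nu$, the group $\exp\mathfrak j(W_\nu)$ is on the list and contains $H_\nu$. This is a contradiction.
\end{proof}

We now take up the notation of Theorem \ref{thm2}, and argue by induction on $n$. The case $n=0$ is trivial. By induction we may discard the points on any fixed proper closed subset of $X$. In particular we may assume that $X$ is geometrically irreducible. We may also assume that $B$ is large, and we put $T=\log B$.

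Let $r$ be the rank of $R^i\pi_*\Q$; we may assume $r\geq1$. Fix a prime
\begin{equation}\label{ell}
\ell>\max(2r^2,\,2^{n+2}n!)
\end{equation}
such that the integral cohomology of the fibers has no $\ell$-torsion. Enlarge $S$ so that the following hold: $\ell$ is invertible in $\oo_S$; the family extends to a smooth projective family over $\mathcal X^\circ$; and there are linear forms $\lambda_0,\dots,\lambda_n$ defining a finite morphism $\mathcal X\to\P^n_{\oo_S}$. Then $\mathbb L=R^i\pi_*\Z_\ell$ is a lisse sheaf on $\mathcal X^\circ$, free of rank $r$. Each integral point $x$ gives a representation $\rho_x$ of $\Gal(\Kb/K)$, unramified outside $S$.

Fix a prime $\pp\notin S$ and an extension of it to $\Kb$. ``Reduction'' will mean reduction at this prime. The trace of a Frobenius element in $\rho_x$ depends only on the class of $x$ modulo the prime in question. So, by Lemma \ref{faltings}, the integral points fall into finitely many classes on which both $\tr\rho_x$ and the reduction $\bar x$ are constant. \emph{It suffices to treat one class.} Choose a point $x_0$ in it. We may assume that $\lambda_0(\bar x)\ne0$, and we put $z=(\lambda_1/\lambda_0,\dots,\lambda_n/\lambda_0)$.

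Let $\mathbb L_0$ be the pullback to $\mathcal X^\circ$ of the sheaf $x_0^*\mathbb L$ on $\Spec\oo_S$. Let $\mathcal P_j\to\mathcal X^\circ$ be the finite \'etale cover classifying a basis of $\mathbb L/\ell^j$ together with a basis of $\mathbb L_0/\ell^j$. The limit $\mathcal P$ of these covers is a right $G$-torsor. We shall use the covers $\mathcal P/J$ with $G_j\subset J\subset G_1$. From now on, implied constants may depend on the data fixed so far, but not on $B$, $j$ or $J$.

\begin{lem}\label{radii}
There are a nonzero $q\in\oo[z]$ and a constant $b$ with the following properties. The preimage $U\subset X$ of $\{q\ne0\}\subset\A^n_K$ lies in $X^\circ$ and is \'etale over $\A^n_K$. For every $j\geq1$, every place $v$, and every $a\in\C_v^n$ with $q(a)\ne0$, the map $z$ on $\mathcal P_j$ is a trivial covering over the open polydisc with center $a$ and radius
\[s_v(a)=\eps_v\,|q(a)|_v^2\,\|a\|_v^{-b}\le1.\]
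Here $\eps_v=1/b$ if $v$ is archimedean, and $\eps_v=|\ell|_v^{2j}$ otherwise.
\end{lem}

\begin{proof}
For suitable $q$, the part of $\mathcal P_1$ over $\{q\ne0\}$ is given by an equation $F(z,w)=0$, where $F\in\oo[z,w]$ is monic in $w$ and its discriminant divides $q$. At a solution $(a,w)$, the Taylor coefficients of $F$ and $q$ are $\ll\|a\|_v^{O(1)}$, and $|\partial_wF|_v\gg|q(a)|_v\|a\|_v^{-O(1)}$. The multiplicative constants are $1$ at finite places. Hensel's lemma, or Rouch\'e's theorem, now gives the case $j=1$. For archimedean $v$ the general case follows, since a polydisc is simply connected.

Let $v$ be finite. The cover $\mathcal P_{j+1}\to\mathcal P_j$ is Galois, with elementary abelian $\ell$-group. Over a closed polydisc it is obtained by taking $\ell$th roots of units, because a Tate algebra is factorial. Up to a constant, a unit has the form $1+g$, where $\sup|g|_v<1$ and $g$ vanishes at the center. If we multiply the radius by $|\ell|_v^2$, then $\sup|g|_v<|\ell|_v^2$, and the binomial series for $(1+g)^{1/\ell}$ converges. The lemma follows by induction on $j$.
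\end{proof}

We discard the points outside $U$. Let $\Sigma$ be the set of the remaining points of our class that have height at most $B$.

\subsection{Bounding rational points on a cover}

By Hermite--Minkowski, all the $\rho_x$ become trivial modulo $\ell$ over one finite extension of $K$. \emph{In this subsection only, we replace $K$ by that extension, leaving $\Sigma$ unchanged.} Our goal, Lemma \ref{curves}, will then hold over the original field as well.

\begin{lem}\label{det}
There is a constant $c$ with the following property. Let $G_j\subset J\subset G_1$, and let $Y$ be the generic fiber of $\mathcal Y=\mathcal P/J$. Let $\Sigma'\subset Y(K)$ be a set of points above $\Sigma$ with at most $w$ distinct reductions. Let $\widetilde C$ be a smooth connected curve over $\Kb$, with a nonconstant map to $Y_{\Kb}$ whose image contains $\Sigma'$. Let $\widetilde D$ be the degree of the pullback of $\OO_X(1)$ to the smooth completion of $\widetilde C$.

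If $\#\Sigma'>c\widetilde D$, then the $\Kb$-points in the image of $\widetilde C$ that lie above $\Sigma$ have at most $cw(T+j)^n$ distinct reductions.
\end{lem}

\begin{proof}
Let $\mathcal Y'\subset\mathcal Y$ be the open set where $\lambda_0\ne0$. Let $\mathcal B$ be the ring of functions on $\mathcal Y'$ that are integral over $\oo[z]$. It is a finite $\oo[z]$-module, with generators $h_1,\dots,h_s$ say. By Zariski's main theorem, $\mathcal Y'$ is open in $\Spec\mathcal B$.

Let $d$ be an even integer, large in terms of $Y$ and the $h_i$. Let $\mathcal F$ be the $K$-span of the functions $h_iz^\gamma$ with $|\gamma|\le d$. At a point $y$ above $U$, we expand functions in the local coordinates $z-z(y)$. Let $\mathcal F'\subset\mathcal F$ consist of the functions vanishing to order at least $d$ at every point of $\Sigma'$. We estimate its codimension from above and from below.

\emph{Step 1: Taylor coefficients.} Let $y$ be a $\C_v$-point above $U$, and put $a=z(y)$. On the polydisc through $y$ supplied by Lemma \ref{radii}, the integral equation of $h_i$ bounds $|h_i|_v$ by a constant times a power of $\|a\|_v$. The constant is $1$ if $v$ is finite. Since $d$ is large, it follows that $|h_iz^\gamma|_v\le(\eta_v\|a\|_v^2)^d$ there, where $\eta_v=4$ for archimedean $v$ and $\eta_v=1$ otherwise. By Cauchy's inequality, the Taylor coefficients of order less than $d$ of $h_iz^\gamma$ at $y$ have absolute value at most
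\begin{equation}\label{cauchy}
\kappa_v(y)^d,\qquad\text{where }\ \kappa_v(y)=\eta_v\|a\|_v^2/s_v(a).
\end{equation}
For $y\in\Sigma'$, the product formula applied to $q(a)$ gives
\begin{equation}\label{sum}
\sum_vn_v\log\kappa_v(y)=O(T+j).
\end{equation}

\emph{Step 2: the upper bound.} We show that
\begin{equation}\label{upper}
\dim\mathcal F/\mathcal F'\ll w\,d^n(T+j)^n.
\end{equation}
Codimension is subadditive, so we may assume that all points of $\Sigma'$ have the same reduction. Let $\mathfrak n\subset\mathcal B$ be its maximal ideal. Put $R=\dim\mathcal F/\mathcal F'$. There are $R$ of the functions $h_iz^\gamma$, and $R$ Taylor coefficients of order less than $d$ at points $y_1,\dots,y_R\in\Sigma'$ (with repetitions), that give a matrix with nonzero determinant $\Delta\in K$. By \eqref{cauchy},
\[|\Delta|_v\le\prod_{k=1}^R\kappa_v(y_k)^d,\]
with an extra factor $R!$ at archimedean places. Since $\dim\mathcal F$ grows polynomially in $d$, we have $R!\le2^{dR}$.

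At $\pp$ we can do better. Let $\varpi$ be a uniformizer and $t\geq d$ an integer. The coordinates $z(y_k)$ are $\pp$-integral, so every element of $\mathcal B$ is bounded by $1$ on the polydisc about $y_k$. An element of $\mathfrak n$ has absolute value at most $|\varpi|_\pp$ at the center, and hence throughout the polydisc shrunk by the factor $|\varpi|_\pp$. So the Taylor coefficients of order less than $d$ of an element of $\mathfrak n^t$ are bounded by $|\varpi|_\pp^{t-d}\kappa_\pp(y_k)^d$.

Since $\mathcal Y\to\mathcal X^\circ$ is \'etale and the reduction is a rational point, $\mathcal B/\mathfrak n^t$ is isomorphic to $\OO_{\mathcal X,\bar x}/\mathfrak m_{\bar x}^t$. Its length is $O(t^{n+1})$, independently of the cover. Thus the $\pp$-integral combinations of our $R$ functions that vanish in $\mathcal B/\mathfrak n^t$ form a sublattice of colength $O(t^{n+1})$. Computing the determinant in a basis of this sublattice gives
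\[|\Delta|_\pp\le|\varpi|_\pp^{R(t-d)-O(t^{n+1})}\prod_{k=1}^R\kappa_\pp(y_k)^d.\]
The product formula and \eqref{sum} now yield $Rt\ll t^{n+1}+Rd(T+j)$. Taking $t$ to be a large constant times $d(T+j)$ gives $R\ll t^n$, which is \eqref{upper}.

\emph{Step 3: vanishing along the curve.} Let $f\in\mathcal F'$ and $|\alpha|<d/2$. Consider the rational function $q^{2d}\partial_z^\alpha f$ on the completion of $\widetilde C$. By \eqref{cauchy} at the place given by $K\subset\C$, it is bounded above $U$ by a constant times $\|z\|^{(b+2)d}$. So it has at most $(b+2)d\widetilde D$ poles, counted with multiplicity. It has at least $(d/2)\,\#\Sigma'$ zeros. If $\#\Sigma'>2(b+2)\widetilde D$, it must vanish identically. In that case every $f\in\mathcal F'$ vanishes to order at least $d/2$ at every point of the image of $\widetilde C$ above $U$.

\emph{Step 4: the lower bound.} Let $y'_1,\dots,y'_W$ be points in the image of $\widetilde C$ that lie above $\Sigma$ and have distinct reductions. They are defined over the valuation ring $\oo'$ of our chosen prime in a finite extension of $K$. The kernels $I_k$ of the evaluation maps $\mathcal B\otimes\oo'\to\oo'$ are pairwise comaximal. So $\mathcal B\otimes\oo'$ surjects onto the finite $\oo'$-module
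\[Q=\prod_{k=1}^W(\mathcal B\otimes\oo')/I_k^{d/2}.\]
Modulo the uniformizer of $\oo'$, this module is killed by all monomials of degree $d/2$ in $z-z(\bar x)$. By Nakayama's lemma, $Q$ is spanned by the $h_iz^\gamma$ with $|\gamma|<d/2$. Passing to the fraction field, we see that the jets of order less than $d/2$ at the $y'_k$ impose independent conditions on $\mathcal F$. By Step 3,
\[\dim\mathcal F/\mathcal F'\ge W\binom{d/2+n-1}{n}\gg Wd^n.\]
Comparison with \eqref{upper} proves the lemma.
\end{proof}

\begin{lem}\label{curves}
Let $C\subset X$ be a geometrically irreducible closed curve over $K$, of degree $D\le B$, that meets $X^\circ$ and does not lie in a fiber of $\Phi$. The number of points of $\Sigma\cap C$ at which $C$ has fewer than $\ell$ geometric branches is $O(DT^{2n})$, uniformly in $C$.
\end{lem}

\begin{proof}
Let $\Sigma_C$ be this set of points; we may assume it is nonempty. Let $C'$ be the normalization of $C\cap X^\circ$. It has genus at most $D^2$ and $O(D)$ punctures. Choose a connected component $E$ of the pullback of $\mathcal P$ to the $K$-curve $C'$. It is a torsor under a closed subgroup $\Pi'\subset G$, the arithmetic monodromy group. Put $\Pi=\Pi'\cap G_1$.

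Apply Lemma \ref{loops} to a connected \'etale cover of $C'_\C$, of bounded degree, that trivializes $\mathbb L/\ell$. Geometric monodromy acts trivially on $\mathbb L_0$. So we obtain elements $(g_i,1)\in\Pi$ for which $\beta(g_1,g_2,g_3)$ is a nonzero integer of absolute value $B^{O(1)}$. The hypothesis of Lemma \ref{groups} therefore holds with some $m\asymp T$.

Take $M=AT^n$, where $A\geq 1$ is a constant to be chosen. For large $B$ we have $M\le\ell^m$. Lemma \ref{groups} gives a list of $O(M)$ subgroups of $\Pi$, all containing $\Pi\cap G_j$ for one $j=O(T)$. These implied constants, and those below, do not depend on $A$.

Let $\Omega$ be the geometric fiber of $\mathcal P$ over $\bar x$. For each $x\in\Sigma$, reduction identifies the geometric fiber over $x$ with $\Omega$, compatibly with $G$. Choose one representative of each $\Pi'$-orbit on the finite set $\Omega/G_j$.

For $x\in\Sigma_C$, choose $x'\in C'(\Kb)$ above $x$. Its field of definition $K'$ has degree less than $\ell$ over $K$. The fiber $E_{x'}$ is a $\Pi'$-orbit, so we can choose $\tau_x\in E_{x'}$ whose image in $\Omega/G_j$ is one of the representatives. Define $\gamma_x:\Gal(\Kb/K)\to G$ by
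\[\sigma\tau_x=\tau_x\gamma_x(\sigma),\]
where $\tau_x$ is viewed in the fiber of $\mathcal P$ over $x$. This is the pair $(\rho_x,\rho_{x_0})$, written in the bases $\tau_x$. So its image is an isospectral subgroup of $G_1$. A pro-$\ell$ group has no proper open subgroup of index less than $\ell$. The image therefore equals $\gamma_x(\Gal(\Kb/K'))$, which is contained in $\Pi'$. Hence it lies in a group $J_0$ on our list.

Put $J=J_0G_j$, so that $J\cap\Pi'=J_0$. Then $y_x=\tau_xJ$ is a $K$-point of the generic fiber $Y$ of $\mathcal P/J$. The curve $E/J_0$ is a connected component of $Y\times_XC'$. Its degree over $C'$ lies between $M$ and $O(M)$. It contains the $K'$-point $(y_x,x')$, so it has fewer than $\ell$ geometric components, and these are conjugate.

By the pigeonhole principle, we can fix $J_0$ and a geometric component $\widetilde C$ of $E/J_0$ that account for $\gg\#\Sigma_C/M$ of the points $x$. Let $\Sigma'$ be the set of the corresponding $y_x$. The degree $M'$ of $\widetilde C$ over $C'_{\Kb}$ satisfies $M/\ell\le M'\ll M$.

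Let $w$ be the number of representatives in $\Omega/G_j$ used by these points. Then $\Sigma'$ has at most $w$ distinct reductions. On the other hand, the points of $\widetilde C$ above one $x'$ give $M'$ distinct elements of $\Omega/J$, all in the $\Pi'G_j$-orbit of $\tau_x$. Different representatives give disjoint orbits. So the points in the image of $\widetilde C$ above $\Sigma$ have at least $wM'$ distinct reductions.

Fix $A$ so large that $M/\ell>c(T+j)^n$, with $c$ as in Lemma \ref{det}. The conclusion of that lemma then fails, so $\#\Sigma'\le cM'D$. Hence $\#\Sigma_C\ll M^2D$.
\end{proof}

\subsection{Bounding integral points on a subvariety}

We return to the original field $K$. The next lemma is the inductive step. Its bound does not depend on the subvariety, not even on its degree.

\begin{lem}\label{step}
Let $V\subset X$ be a closed $K$-subvariety of positive dimension. Then at least one of the following holds.
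\begin{itemize}
\item[(a)] $V$ is contained in a geometrically irreducible $K$-subvariety lying in a fiber of $\Phi$.
\item[(b)] Some form over $K$ of degree $O(T^{2n})$ vanishes on $\Sigma\cap V$ but not on $V$.
\end{itemize}
\end{lem}

\begin{proof}
We first enlarge $V$, by a stabilization argument familiar from zero estimates. Let $A$ be a large integer constant, and put $\delta_i=A^i\lceil T^{2n}\rceil$ for $0\le i\le n$. Let $Z_i$ be the zero set of all $K$-forms of degree at most $\delta_i$ that vanish on $V$. For large $B$ we have $X\supset Z_0\supset\dots\supset Z_n\supset V$. Choose irreducible components $V_i$ of $Z_i$ over $K$ with $V_0\supset\dots\supset V_n\supset V$. Their dimensions lie between $1$ and $n$, so $V_i=V_{i+1}$ for some $i$.

Call this variety $W$, and let $k$ and $D$ be its dimension and degree. Put $\delta=\delta_i$ and $\nu=\delta_{i+1}=A\delta$. By B\'ezout, $D\le\delta^N$. If $A$ is large, Theorem \ref{hilbert} gives
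\begin{equation}\label{many}
H_W(\nu)>\frac D2\binom{\nu+k}{k}\ge\frac{D(\nu+2)^k}{2^{k+1}k!}.
\end{equation}

A $K$-form of degree $\nu$ that vanishes on $V$ also vanishes on $W$. So (b) holds if some $K$-form of degree $\nu$ vanishes on $\Sigma\cap W$ but not on $W$. Suppose there is no such form. Then $\Sigma\cap W$ contains a set $\Xi$ of $H_W(\nu)$ points that impose independent conditions on forms of degree $\nu$.

These points are rational, so they lie on every geometric component of $W$. By \eqref{many} and the upper bound in Theorem \ref{hilbert}, each component has degree greater than $D/2$. Hence $W$ is geometrically irreducible. If it lies in a fiber of $\Phi$, then (a) holds. We assume that it does not, and derive a contradiction.

For every point $p\notin\Xi$, some form of degree $\nu+1$ vanishes on $\Xi$ but not at $p$. Indeed, the forms of degree $\nu$ are spanned by those that are nonzero at no more than one point of $\Xi$. One of these is nonzero at $p$, and we multiply it by a suitable linear form. Multiplying once more by arbitrary linear forms, we see that the linear system $\Lambda$ of forms of degree $\nu+2$ through $\Xi$ has base locus $\Xi$ and immerses $\P^N\setminus\Xi$.

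Let $C$ be the reduced intersection of $W$ with $k-1$ general members of $\Lambda$ defined over $K$. It contains $\Xi$ and has no isolated points. By Bertini's theorem \cite[\S6]{Jo}, applied to $W\setminus\Xi$, it is a geometrically irreducible curve. Its degree is at most $D(\nu+2)^{k-1}$, which is at most $B$ for large $B$.

The curve $C$ does not lie in a fiber of $\Phi$. To see this, consider the tangent lines to the smooth locus of $(W\cap X^\circ)\setminus\Xi$. By Lemma \ref{hodge}(b), those along which $\Phi$ has nonzero derivative form a dense Zariski-open set. Now consider pairs consisting of $k-1$ members of $\Lambda$ and a point of this smooth locus where they meet transversally. These pairs form an irreducible variety, which dominates both the space of tangent lines and $\Lambda^{k-1}$. So a general $C$ has a tangent line in that open set.

A further general member of $\Lambda$ does not contain $C$. By B\'ezout, the total number of branches of $C$ at the points of $\Xi$ is at most $D(\nu+2)^k$. By \eqref{many}, at least half the points of $\Xi$ have at most $2^{k+2}k!$ branches. This is less than $\ell$ by \eqref{ell}. Lemma \ref{curves} and \eqref{many} now give
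\[D(\nu+2)^k\ll\#\Xi\ll D(\nu+2)^{k-1}T^{2n},\]
with constants independent of $A$. Since $\nu\ge AT^{2n}$, this is impossible for large $A$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm2}}

We prove the following by descending induction on $k$, for $0\le k\le n$.

\begin{quote}
$(\star)_k$: The set $\Sigma$ is covered by $O(T^{2n(n-k)})$ geometrically irreducible $K$-subvarieties lying in fibers of $\Phi$, together with a collection of closed $k$-dimensional $K$-subvarieties of $X$ of total degree $O(T^{2n(n-k)})$.
\end{quote}

For $k=n$ take $X$ itself. Suppose that $(\star)_k$ holds with $k\ge1$, and apply Lemma \ref{step} to each variety $V$ in the second collection. In case (a), replace $V$ by one variety lying in a fiber. In case (b), replace it by the components of its intersection with the hypersurface provided. These have dimension $k-1$ and total degree $O(T^{2n}\deg V)$. This proves $(\star)_{k-1}$.

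In $(\star)_0$ the second collection consists of $O(T^{2n^2})$ closed points. We keep only those that belong to $\Sigma$. Each of them is geometrically irreducible and lies in a fiber. Since $T=\log B$, Theorem \ref{thm2} follows. \qed

\end{document}
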